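# Hyperbolicity and rigidity of Lorenz renormalization for every critical exponent

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix a real critical exponent $\alpha>1$, and write $(a,b)$ for the monotone renormalization type $(01^a,10^b)$.

**Previous results.**

- Martens and Winckler [MW1] treated the types with $\alpha+\sigma_0\le a+1\le 2\alpha-\sigma_0$ and $b_0\le b\le\Lambda b_0$, where $\Lambda<1+(\sigma_0/\alpha)^2$ and $b_0$ is large. They constructed an invariant set $\mathcal K$, periodic points and unstable manifolds. They left open hyperbolicity, the exact unstable dimension, and uniqueness of the orbit with given combinatorics.
- For $a,b$ both large, [MW2] gives a fixed point of unstable dimension at least three, and maps of the same type whose renormalizations degenerate. It conjectures that the fixed point is hyperbolic with unstable dimension exactly three, and that its topological class has codimension two and is foliated by rigidity classes of codimension one.
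- Winckler [W2] conjectured a classification into three cases (A), (B), (C). His numerics for symmetric types suggest a threshold near $2\alpha-1$.
- Further existence results are in [GW, G], and complex bounds are in [GG].

To my knowledge, the only previous proof of hyperbolicity is the computer-assisted one in [W1], for $\alpha=2$ and type $(1,2)$.

**What is new.** For every $\alpha>1$ we prove:

- **A.** Hyperbolicity, uniqueness, exponential convergence and $C^{1+r}$ rigidity for the combinatorics of [MW1], with a wider range of $b$.
- **B.** Existence and hyperbolicity of a fixed point for all but finitely many types with $\min(a,b)>\alpha-1$, with the exact threshold for its unstable dimension.
- **C.** The conjectures of [MW2] just listed, on an absorbing region, also for nonstationary combinatorics.
- **D.** The topological classes of [MW1] also contain degenerating maps, so the convergence in A cannot be global.

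We do not treat nonmonotone types, $\min(a,b)\le\alpha-1$, or arbitrarily large initial distortion.

That long return times make renormalizations almost pure power maps is the idea of [MW1, MW2], and [W2] studies the resulting truncation numerically. Here we reduce the operator, with errors small in Lipschitz norm, to an explicit map of one real variable. The reduction is written in Shilnikov's cross form. The passage from convergence to rigidity adapts the classical scheme of [MS, Ch. VI].

## 2. Setting and results

### Lorenz maps

Put the critical point at $0$. A *Lorenz map* on $I=[-u_+,u_-]$, with $u_\pm>0$, is given by
$$f(\pm y)=\pm h_\pm^{-1}(y^\alpha),\qquad y>0.$$
Here $h_\pm$ are increasing diffeomorphisms with $h_\pm(-u_\pm)=0$, and the inverse branches $G_\pm=h_\pm^{1/\alpha}$ satisfy $G_\pm(y)\ge y$ on $[0,u_\mp]$. The maps of [MW1] are thus restricted to the interval between their critical values. The ratio $q=u_+/u_-$ records the position of the critical point.

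For $\omega=(a,b)$ put $a_+=a$, $a_-=b$ and
$$\hat h_\pm(y)=h_\pm\bigl(-G_\mp^{a_\mp}(-y)\bigr).\tag{1}$$
The map $f$ is *$\omega$-renormalizable* if $\hat h_\pm$ define a Lorenz map on an interval $\hat I=[-\hat u_+,\hat u_-]\subset\operatorname{int}I$. Then $u_\mp=G_\pm^{a_\pm}(\hat u_\mp)$.

We always have $\max(a,b)\ge2$, say $b\ge2$. The Lorenz condition for $\hat h$ gives successively
$$\hat u_+<G_-(0)\le G_-^b(-\hat u_-),\qquad \hat u_-<G_+(-\hat u_+)\le G_+^a(-\hat u_+),\qquad \hat u_+<G_-(-\hat u_-).$$
So $\hat I$ and the intervals $\pm G_\pm^k(\pm\hat I)$, $1\le k\le a_\pm$, are disjoint, and (1) describes the usual first return map.

### Coordinates

Let $s_\pm=Dh_\pm(0)^{1/(\alpha-1)}$, and rescale linearly so that $s_++s_-=1$. Write
$$h_\pm(y)=s_\pm^{\alpha-1}\Bigl(v_\pm+\int_0^ye^{\varphi_\pm}\Bigr),\qquad w_\pm=\log v_\pm,\qquad \tau=\log\frac{s_-}{s_+},$$
where $\varphi_\pm(0)=0$. We identify $f$ with $(w,\tau,\varphi)$.

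The renormalization $f'=R_\omega f$ is given by $h'_\pm(y)=\sigma^{-\alpha}\hat h_\pm(\sigma y)$, where $\sigma=\hat s_++\hat s_-$. Primes always refer to $f'$, and derivatives are written $D$. Put
$$\rho=\sigma/\min(u_+,u_-).$$

If a Lorenz map has $\operatorname{osc}\varphi_\pm<\log\alpha$, then $(\max u)^\alpha\le2\alpha\max u$. Hence $u_\pm\le K_0:=(2\alpha)^{1/(\alpha-1)}$ and $v_\pm\le\alpha K_0$. Put $K_1=3\alpha K_0$, and choose $K\ge\alpha K_1$ with $K_1+\alpha K\le(K/2)^\alpha$.

We extend $\varphi_\pm$ to $J=[-K,K]$, which does not affect the dynamics. On $J$ let
$$\|\varphi\|=\max_\pm\sup|D\varphi_\pm|,\qquad \|\varphi\|_2=\max\bigl(\|\varphi\|,\operatorname{Lip}D\varphi_\pm\bigr).$$
The first is the nonlinearity norm.

Fix $0<\delta<\log\alpha$ and $M\ge1$. Let $\mathcal P=\mathcal P(\delta,M)$ consist of all triples, Lorenz or not, with
$$w\in Q:=(-\infty,\log K_1]^2,\qquad \operatorname{osc}\varphi_\pm\le\delta,\qquad\|\varphi\|\le M,\qquad\|\varphi\|_2<\infty.$$
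For such a triple, $h_\pm$ has a zero $-u_\pm\in J$ with $u_\pm\asymp v_\pm$, and $G_\pm$ maps $[-u_\pm,K]$ into $[0,K/2]$. Unless stated otherwise, constants $c,C$ and the meaning of "large" depend only on $\alpha,\delta,M$.

Let $\mathcal A$ be the Banach space of pairs $\varphi$ that are holomorphic on $|y|<2K$, real on the real axis and zero at $0$, with norm $\sup|D\varphi_\pm|$ over that disc.

### Results

For a closed interval $\mathcal I$ and $\eta>0$, let $\mathcal B=\{\|\varphi\|_2\le\eta\}$. Let $\mathcal N$ be the set of Lorenz maps with $(\tau,\varphi)\in\mathcal I\times\mathcal B$.

An *orbit* of type $(\omega_n)$ is a sequence of $\omega_n$-renormalizable maps with $f_{n+1}=R_{\omega_n}f_n$. It is *bounded* if $(\tau_n)$ is bounded. It *degenerates* if $\log q_n$ eventually alternates in sign and grows exponentially in modulus.

For a finite set of types $\Omega$, we say that $R$ has a *hyperbolic horseshoe of index $k$* in $\mathcal N$ if the following hold.

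- **(H1)** Each sequence in $\Omega^{\mathbb Z}$ is the type of exactly one bounded orbit in $\mathcal N$. This orbit lies in $\mathbb R^3\times\mathcal A$ and depends continuously on the sequence. Near its points the operators are analytic maps of $\mathbb R^3\times\mathcal A$.
- **(H2)** Along these orbits there is a $DR$-invariant splitting $E^u\oplus E^s$ of $\mathbb R^3\times\mathcal A$, with $\dim E^u=k$ and uniformly bounded projections. In an equivalent norm, $DR$ uniformly expands $E^u$ and uniformly contracts $E^s$.
- **(H3)** Any two bounded forward orbits in $\mathcal N$ of the same type approach each other exponentially, with $\varphi$ measured in $\|\cdot\|$.

Two maps are *$C^r$-equivalent* if a $C^r$ diffeomorphism sends $f^j(0^\pm)$ to $\tilde f^j(0^\pm)$ for all $j\ge1$. It then conjugates them on the closures of the critical orbits, which are the Cantor attractors of [MW1, MW2].

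**Theorem A.** *Let $A$ be a nonempty set of integers in $(\alpha-1,2\alpha-1)$. Put $\theta=(\max A+1)/\alpha-1$ and fix $1\le\Lambda<1/\theta$. Let $\Omega=\{(a,b):a\in A,\ b_0\le b\le\Lambda b_0\}$. If $b_0$ is large, depending also on $\Lambda$, there are a compact $\mathcal I$ and $\eta>0$ such that:*

1. *$R$ sends the $\Omega$-renormalizable maps of $\mathcal N$ into $\mathcal N$, and has a hyperbolic horseshoe of index $2$ there.*
2. *The maps in $\mathcal N$ of any given type in $\Omega^{\mathbb N}$ form a Lipschitz graph over $\mathcal I\times\mathcal B$. Any two of them are $C^{1+r}$-equivalent for some $r>0$.*
3. *For the types and the set $\mathcal K$ of [MW1], $\mathcal I$ can be chosen so that every infinitely $\Omega$-renormalizable map in $\mathcal K$ with negative Schwarzian derivative enters $\mathcal N$. Any two such maps of the same type are $C^{1+r}$-equivalent. Every two-sided orbit of such maps with uniformly $C^3$-bounded diffeomorphic parts is an orbit of (H1).*

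The types of [MW1] are covered because there $\theta\le1-\sigma_0/\alpha$. The last assertion applies to the periodic orbits of [MW1]. It also applies to its limit set, which consists of pure decompositions of bounded distortion and so is bounded in $C^3$ [MW1, §§7–8].

**Theorem B.** *If $\min(a,b)>\alpha-1$ and $\max(a,b)$ is large, then $R_{(a,b)}$ fixes exactly one Lorenz map in $\mathcal P$. This fixed point is analytic and hyperbolic. Its unstable dimension is $2$ if $\min(a,b)<2\alpha-1$, and $3$ if $\min(a,b)\ge2\alpha-1$.*

For $1<\alpha<2$ this covers all but finitely many monotone types.

**Theorem C.** *There is $c_0>0$ such that the following hold for large $n_0$, with $\Omega=\{(a,b):n_0\le a,b\le e^{c_0n_0}\}$, $\mathcal I=\mathbb R$ and a suitable $\eta$.*

1. *$R$ has a hyperbolic horseshoe of index $3$ in $\mathcal N$. Every infinitely $\Omega$-renormalizable map in $\mathcal P$ enters $\mathcal N$ and stays there.*
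2. *The set $\mathcal T$ of maps in $\mathcal N$ of any given type in $\Omega^{\mathbb N}$ is a Lipschitz graph over $\mathbb R\times\mathcal B$, so it has codimension two.*
3. *The $C^1$-equivalence classes in $\mathcal T$ are Lipschitz graphs over $\mathcal B$, so they foliate $\mathcal T$ with codimension one.*
4. *One class consists of the maps attracted to the horseshoe. The orbits in all other classes degenerate.*

**Theorem D.** *Fix $a>\alpha-1$. For all sufficiently large $b$ there are infinitely $(a,b)$-renormalizable maps with $\varphi=0$ whose orbits degenerate.*

Thus for $\alpha-1<a<2\alpha-1$ and large $b$, the fixed point attracts a neighbourhood in its topological class, but not the whole class. This is the coexistence predicted by case (C) of [W2]. We do not construct the period-two orbit also predicted there.

## 3. A priori estimates

Put $\kappa=e^\delta/\alpha<1$ and $\gamma=1-1/\alpha$. For one branch of a triple in $\mathcal P$, drop the sign and set
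$$z_k(y)=G^k(y),\qquad \ell_k=\log z_k,\qquad\Delta_k=\log Dz_k\qquad(-u<y\le K).$$

Since $h(y)\ge(u+y)\min Dh$, we have $DG/G\le\kappa/(u+y)$. Hence $\ell_{k+1}=\Phi(\ell_k)$, where $\Phi(\ell)=\alpha^{-1}\log h(e^\ell)$ satisfies $0<D\Phi\le\kappa$. In particular $G(y)/y$ decreases for $y>0$, and
$$0<D\ell_k(y)\le\frac{\kappa^k}{u+y}\qquad(k\ge1).\tag2$$
The chain rule gives
$$\Delta_n=-n\log\alpha-(\alpha-1)\sum_{k=1}^n(\ell_k-\log s)+\sum_{k=0}^{n-1}\varphi(z_k),\tag3$$
$$\log D\hat h_+(y)=(\alpha-1)\log s_++\varphi_+(-z_b^-(-y))+\Delta_b^-(-y).\tag4$$
Every statement has a mirror version, which exchanges the signs and sends $(a,b,q,\tau)$ to $(b,a,1/q,-\tau)$.

**Lemma 1.** *With $C_\delta$ independent of $M$,*
$$|D\Delta_n(y)|\le\frac{C_\delta(1+\|\varphi\|)}{u+y},\qquad |D\log D\hat h_\pm(y)|\le\frac{C_\delta(1+\|\varphi\|)}{u_\mp-y}.$$
*If $\rho\le1/(2K)$, then $\varphi'$ is defined on $J$, and*
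$$\|\varphi'\|\le C_\delta\,\rho\,(1+\|\varphi\|),\qquad\|\varphi'\|_2\le C\rho\,(1+\|\varphi\|_2).$$

*Proof.* For the first two bounds, differentiate (3) and (4) and sum (2).

Next, $|D^2\Phi|\le C$ and $D^2\ell_{k+1}=D\Phi\,D^2\ell_k+D^2\Phi\,(D\ell_k)^2$. Induction gives $|D^2\ell_k|\le C\kappa^k/(u+y)^2$. So the second derivative of (4) is at most $C(1+\|\varphi\|_2)/(u_--y)^2$ in modulus, almost everywhere. Now use $D\varphi'(y)=\sigma\,(D\log D\hat h)(\sigma y)$. ∎

Call a Lorenz map in $\mathcal P$ *$\omega$-admissible* if $z_{a_\pm}^\pm(0)\le u_\mp$. Renormalizable maps are admissible.

**Lemma 2.** *Let $f$ be admissible with $q\ge1$, and put $e_b=1/(\alpha^b-1)$. With constants depending only on $\alpha$, we have $G_\pm(0)\ge c\min u$ and*
$$cq^{1/\gamma}\le e^\tau\le Cq^{1/\gamma+e_b},\tag5$$
$$\rho\le C\Bigl(\kappa^{b/(\alpha-1)}+\kappa^{a/(\alpha-1)}q^{\,1+e_b-a/(\alpha-1)}\Bigr).\tag6$$

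*Proof.* We have
$$s_\pm^{\alpha-1}u_\pm\asymp G_\pm(0)^\alpha\le u_\mp^\alpha\le h_\pm(u_\mp)\asymp s_\pm^{\alpha-1}u_+.$$
Therefore $s_+^{\alpha-1}u_+\asymp u_-^\alpha$, $s_-\ge cu_+$ and $G_\pm(0)\ge cu_-$.

Iterating $G_-(y)/s_-\ge c((y+u_-)/s_-)^{1/\alpha}$ gives $u_+\ge z_b^-(0)\ge cs_-(u_-/s_-)^{\alpha^{-b}}$. Hence $s_-\le Cu_+q^{e_b}$, and (5) follows.

By (2), $DG_-^b(0)\le\kappa^bq$, so $\hat s_+^{\alpha-1}\le C\kappa^bu_-^{\alpha-1}$. Each of the $a$ factors of $DG_+^a(0)$ is at most $\kappa u_-/u_+$, so $\hat s_-\le Cs_-(\kappa/q)^{a/(\alpha-1)}$. These give (6). ∎

Write $\langle\tau\rangle=1+\max(\tau,0)$. If $\alpha-1<a\le b$ and $b$ is large, every admissible map satisfies
$$\rho\le C\bigl(e^{-cb}+e^{-ca\langle\tau\rangle}\bigr),\tag7$$
with constants independent of $M$. Indeed, for $q\ge1$ the exponent of $q$ in (6) is at most $-ca$, and $1+\log q\asymp\langle\tau\rangle$ by (5). For $q\le1$ use the mirror lemma: then $\tau\le C$, and the exponent of $1/q$ is nonpositive because $b\ge\alpha$.

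**Lemma 3.** *Let $f\in\mathcal P$ be renormalizable, with $m=\hat u_-\ge\hat u_+$. Then $m\le(1-c)u_-$ and $m\le C\hat s_+$. Consequently every renormalizable $f\in\mathcal P$ has $\hat u_\pm\le C\sigma$, and $f'\in\mathcal P$ if $\rho$ is small.*

*Proof.* Put $t=m/u_-<1$ and $B=G_-^b(-m)$. Since $u_+\le G_-^b(m)$, integrating (2) over $[-m,m]$ gives $B/u_+\ge((1-t)/2)^\kappa$.

The Lorenz condition for $\hat h$ gives $m^\alpha\le h_+(-B)$, and $h_+(0)\le u_-^\alpha$. Thus
$$\alpha(1-t)\ge1-t^\alpha\ge1-\frac{h_+(-B)}{h_+(0)}\ge e^{-\delta}\frac B{u_+}\ge c(1-t)^\kappa.$$
As $\kappa<1$, we get $1-t\ge c$.

By Lemma 1, $\hat h_+$ has bounded distortion on $[-m,m]$. Hence
$$m^\alpha\le\hat h_+(m)-\hat h_+(-\hat u_+)\le Cm\,\hat s_+^{\alpha-1}.$$
If $\rho$ is small, Lemma 1 gives $|D\varphi'|\le C\rho$ on $J$ and on the interval of $f'$. So $v'_\pm\le\alpha K_0$ and $f'\in\mathcal P$. ∎

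## 4. The one-dimensional model

Put $\beta=\log\alpha/(\alpha-1)$ and
$$p_1(x)=\frac x\alpha,\qquad p_{k+1}(x)=\frac1\alpha\log(e^x+e^{p_k(x)}),\qquad L_n=\beta n+\sum_{k=1}^np_k.$$
Write $x_\pm=w_\pm-\log s_\pm$. When $\varphi=0$, we have $\ell_k(0)=\log s+p_k(x)$ and $\Delta_n(0)=-(\alpha-1)L_n(x)$.

With $\pi_k=1/(1+e^{p_k-x})$,
$$\alpha Dp_{k+1}=Dp_k+\pi_k(1-Dp_k).\tag8$$
Induction gives
$$0<Dp_k\le1/\alpha,\qquad|D^2p_k|\le C,\qquad\max(x/\alpha,\,x/\alpha^k)\le p_k\le\max(x,0)/\alpha+C.$$

By contraction, the equations
$$X_+=\tau+p_b(X_-),\qquad X_-=-\tau+p_a(X_+)\tag9$$
have a unique solution $X(\tau)$. Put $W_\pm(\tau)=X_\pm(\tau)+\log s_\pm$.

The *centre* $(W(\tau),\tau,0)$ satisfies $u_\mp=G_\pm^{a_\pm}(0)$. Hence $G_\pm(u_\mp)>u_\mp$, and the centre is an admissible Lorenz map. Its value of $\tau'=\log(\hat s_-/\hat s_+)$ is
$$T(\tau)=T_\omega(\tau):=\tau-L_a(X_+(\tau))+L_b(X_-(\tau)).$$
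With $P_\pm=Dp_{a_\pm}(X_\pm)$, we have
$$\pm DX_\pm=\frac{1-P_\mp}{1-P_+P_-}\in[\gamma,1],\qquad DT=1-DL_a(X_+)|DX_+|-DL_b(X_-)|DX_-|.\tag{10}$$

**Lemma 4.**

*(i) For all $\tau$, we have $DT\le1-c\min(a,b)$, $|DT|\le a+b$ and $D(W_+-W_-)\ge\gamma^2$.*

*(ii) Fix $a$, and let $b\to\infty$ with $\tau/b$ in a fixed compact subset of $(0,\infty)$. Put $\theta_a=(a+1)/\alpha-1$ and $r=e^{-\gamma\tau}$. Then*
$$T=-\theta_a\tau+\beta b+O(1),\qquad DT=-\theta_a-\Sigma+O(r+\alpha^{-b/2}),$$
*where $cr^\gamma\le\Sigma\le Cbr^\gamma$. Here constants may depend on $a$ and on the compact set.*

*Proof.* (i) Adding the equations (9) and using $p_k\ge x/\alpha$ gives $X_++X_-\ge0$. So one of $X_\pm$ is nonnegative. For $x\ge0$ we have $\pi_k\ge c$, hence $DL_n\ge cn$ by (8). Now (10) gives the bounds on $DT$. It also gives
$$D(W_+-W_-)=DX_+-DX_--1=\frac{(1-P_+)(1-P_-)}{1-P_+P_-}\ge\gamma^2.$$

(ii) The bounds on $p_k$ give $X(0)=O(1)$, so $\pm X_\pm\asymp b$ by (10). Then $p_b(X_-)=O(1)$, and (9) gives
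$$X_+=\tau+O(1),\qquad X_-=-\gamma\tau+O(1).$$

At $X_+$ we have $1-\pi_k=O(r)$. Hence $p_k=\tau/\alpha+O(1)$ and $Dp_k=1/\alpha+O(r)$.

At $X_-$ we have $\pi_k\le\pi_1\asymp r^\gamma$. For $k\ge b/2$ we also have $\pi_k\le e^{X_-(1-\alpha^{-k})}\le Cr$. So (8) gives $P_-=O(r+\alpha^{-b/2})$. Summing the recursions for $p_k$ and $Dp_k$ at $X_-$ yields
$$(\alpha-1)\sum_{k\le b}p_k=X_-+O(1),\qquad(\alpha-1)DL_b=1-P_-+\alpha\Sigma,$$
where $\alpha\Sigma=\sum_{k<b}\pi_k(1-Dp_k)$. Substitute these into the formulas for $T$ and $DT$. ∎

## 5. Reduction to the model

Suppose $a+b\le N$ on $\Omega$, where $N$ is large. Call $(\Omega,\mathcal I)$ *$\varepsilon$-thin* if $N^6\varepsilon\le1$, and $\rho\le\varepsilon$ for every $\omega\in\Omega$ and every $\omega$-admissible map with $\tau\in\mathcal I$. In this situation put
$$\eta=N\varepsilon,\qquad\mu=N^5\varepsilon,\qquad|(w,\tau,\varphi)|_*=\max\Bigl(\frac{|w|}{N^2},\,|\tau|,\,\frac{\|\varphi\|}{N\eta}\Bigr),$$
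where $|w|=\max|w_\pm|$.

**Proposition 5.** *Let $(\Omega,\mathcal I)$ be $\varepsilon$-thin and $\omega\in\Omega$. There are functions $U,E,V$ of $(w',\tau,\varphi)\in Q\times\mathcal I\times\mathcal B$, with $U\in Q$, such that the equations*
$$w=U(w',\tau,\varphi),\qquad\tau'=T_\omega(\tau)+E(w',\tau,\varphi),\qquad\varphi'=V(w',\tau,\varphi)\tag{11}$$
*have the following properties.*

1. *They hold whenever $f\in\mathcal N$ is $\omega$-renormalizable and $f'=R_\omega f$.*
2. *Conversely, they imply that $f$ is a Lorenz map and that $f'$ is obtained from it by (1) and rescaling. So $f$ is $\omega$-renormalizable if $f'$ is a Lorenz map.*
3. *We have $|U-W(\tau)|\le1$, $|E|\le\mu$ and $\|V\|_2\le\eta/2$. In the norm $|\cdot|_*$,*
$$\operatorname{Lip}U\le C/N^2,\qquad\operatorname{Lip}E\le\mu,\qquad\operatorname{Lip}V\le C/N.$$

*The same holds with the norm of $\mathcal A$ in place of both $\|\cdot\|$ and $\|\cdot\|_2$. In that case $U,E,V$ are analytic, and so is $R_\omega$ near every solution of (11).*

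*Proof.* We compute with $C^2$ functions $\varphi$. The resulting Lipschitz bounds extend to all of $\mathcal B$ by approximation in $\|\cdot\|$. A dot denotes differentiation along a path of triples, and $|\dot f|=\max(|\dot w|,|\dot\tau|,\|\dot\varphi\|)$.

*Step 1: variations.* Write $\int_0^ze^\varphi=ze^{\psi(z)}$, so that $\psi(z)=\log\int_0^1e^{\varphi(tz)}dt$. Then $\psi,D\psi,D^2\psi$ are $O(\eta)$, and $\dot\psi,D\dot\psi$ are $O(\|\dot\varphi\|)$. Moreover
$$\alpha\Phi(\ell)=(\alpha-1)\log s+\log\bigl(e^w+e^{\ell+\psi(e^\ell)}\bigr).$$
The function $\log(e^{t_1}+e^{t_2})$ has bounded first and second derivatives, and $\log s$ is $1$-Lipschitz in $\tau$. Hence $|\dot\Phi|+|D\dot\Phi|\le C|\dot f|$.

On $[-u/2,K]$ we have $h(y)\asymp s^{\alpha-1}(v+|y|)$. So $|\dot\ell_1|\le C|\dot f|$ and $|D\dot\ell_1|\le C|\dot f|/v$ there. Now use (2), (3) and the recursions
$$\dot\ell_{k+1}=D\Phi\,\dot\ell_k+\dot\Phi,\qquad D\dot\ell_{k+1}=D\Phi\,D\dot\ell_k+(D^2\Phi\,\dot\ell_k+D\dot\Phi)D\ell_k.$$
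On $[-u/2,K]$ we obtain
$$|\dot\ell_k|\le C|\dot f|,\quad|D\dot\ell_k|\le\frac{Ck\kappa^k|\dot f|}v,\quad|\dot\Delta_k|\le Ck|\dot f|,\quad|D\dot\Delta_k|\le\frac{C|\dot f|}v.\tag{12}$$

By (4), $\log\hat s_\pm$ and $\log\sigma$ therefore vary at rate at most $CN|\dot f|$. Wherever $\rho\le C\varepsilon$, Lemma 1 and differentiation of $D\varphi'(y)=\sigma(D\log D\hat h)(\sigma y)$ give
$$\|\varphi'\|_2\le C\varepsilon,\qquad\|\dot\varphi'\|\le C\eta|\dot f|.\tag{13}$$

*Step 2: comparison with the model.* Let $O_1$ denote any quantity $e$ with
$$|e|\le C\eta,\qquad|\dot e|\le C(\eta|\dot f|+\|\dot\varphi\|).$$
Replacing $\varphi$ by $0$ changes $\Phi$ and $D\Phi$ by $O(\eta)$, and changes $\dot\Phi$ by $O(\eta|\dot f|+\|\dot\varphi\|)$. Subtracting the two contracting recursions gives $\ell_k(0)=\log s+p_k(x)+O_1$, uniformly in $k$.

Define
$$\lambda_\pm=\log\frac{\hat s_\pm}{s_\pm},\qquad\xi_\pm=w_\pm-\log\int_{-z^\mp_{a_\mp}(0)}^0e^{\varphi_\pm}.$$
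Since $\tau'=\tau+\lambda_--\lambda_+$, we get from (3) and (4)
$$\xi_\pm=x_\pm\mp\tau-p_{a_\mp}(x_\mp)+O_1,\qquad\tau'=\tau-L_a(x_+)+L_b(x_-)+N\,O_1.\tag{14}$$

*Step 3: solving for $w$.* We have $\hat h_\pm(0)=h_\pm(0)(1-e^{-\xi_\pm})$. So the renormalization has first coordinate $w'$ exactly when
$$1-e^{-\xi_\pm}=\zeta_\pm:=\sigma\exp\bigl(w'_\pm-w_\pm+(\alpha-1)\lambda_\pm\bigr).\tag{15}$$
For an admissible map and $w'\in Q$, (2) gives $\zeta_+\le C\sigma DG_-^b(0)/u_+\le C\sigma/u_-\le C\varepsilon$. The same holds for $\zeta_-$.

Consider the box $|w-W(\tau)|\le1/N$, which lies in $Q$, and let $\varphi\in\mathcal B$. By Step 1, the quantities $\rho$, $\zeta_\pm$ and $G_\pm(0)/\min u$ differ by bounded factors from their values at the centre. Thus in the box
$$\rho,\zeta_\pm\le C\varepsilon,\qquad G_\pm(0)\ge c\min u,\qquad|\dot\zeta|\le C\eta(|\dot w'|+|\dot f|).$$
By (14), the map $w\mapsto w-\xi-\log(1-\zeta)$ has Lipschitz constant at most $1/\alpha+C\eta$ on the box, and it moves $W(\tau)$ by $O(\eta)$. As $\eta\le N^{-5}$, it has a unique fixed point $U$ in the box, and $|U-W|\le C\eta$.

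Define $E$ and $V$ by evaluating $\tau'$ and $\varphi'$ at $w=U$. Then (13) and (14) give $|E|\le CN\eta\le\mu$ and $\|V\|_2\le\eta/2$.

If $f\in\mathcal N$ is renormalizable, then $w'\in Q$ by Lemma 3, so $\xi=O(\varepsilon)$ by (15). By (14), $x$ solves (9) up to $O(\eta)$. Thus $w$ lies in the box and equals $U$. This proves property 1.

Conversely, (11) gives $f'\in\mathcal P$. So $0<\hat u_\mp\le K\sigma<G_\pm(0)$, and hence $G_\pm(\hat u_\mp)>\hat u_\mp$. Since $u_\mp=G_\pm^{a_\pm}(\hat u_\mp)$, we get $G_\pm(u_\mp)>u_\mp$. As $G(y)/y$ decreases, $f$ is a Lorenz map. This proves property 2.

*Step 4: Lipschitz bounds.* Let $|(\dot w',\dot\tau,\dot\varphi)|_*\le1$. Differentiate (15), using (14), $x=X+O(\eta)$ and $|D^2p_k|\le C$. This gives
$$\dot x=DX(\tau)\dot\tau+O(N^2\eta+\eta|\dot f|).$$
Hence $|\dot f|\le C$. Then (14) gives $\dot\tau'=DT(\tau)\dot\tau+O(N^3\eta)$, and (13) gives $\|\dot\varphi'\|\le C\eta$. These are the bounds in property 3.

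*Step 5: the analytic case.* If $\varphi$ has norm at most $\eta$ in $\mathcal A$, Cauchy's estimate gives $|D^2\varphi|\le\eta$ on $|y|\le K$. For complex $|y|\le2K\sigma$, the point $\ell_1(y)$ is within $O(\varepsilon)$ of the real point $\ell_1(0)$.

On an $O(\varepsilon)$-neighbourhood of the half-line $\ell\le\log(K/2)$, the formula for $\Phi$ gives the same bounds as before, including $|D\Phi|\le1/\alpha+O(\eta)\le\kappa$. Inductively every $\ell_k(y)$ stays in that neighbourhood. So the estimates leading to (13) hold on the whole disc $|y|<2K$.

The formulas are also locally bounded and holomorphic for complex triples near a real one. This gives analyticity of $R_\omega$, and the implicit function theorem gives that of $U,E,V$. ∎

## 6. Hyperbolicity

**Proposition 6.** *Let $(\Omega,\mathcal I)$ be $\varepsilon$-thin. Suppose that one of the following holds for all $\omega\in\Omega$:*

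- *(C) $|DT_\omega|\le1-2\mu$ on $\mathcal I$, and $T_\omega(\mathcal I)+[-2\mu,2\mu]\subset\mathcal I$;*
- *(E) $|DT_\omega|\ge1+2\mu$ on $\mathcal I$, and $T_\omega(\mathcal I)\supset\mathcal I+[-2\mu,2\mu]$.*

*Then $R$ has a hyperbolic horseshoe in $\mathcal N$, of index $2$ under (C) and index $3$ under (E).*

*Put $f^u=w$, $f^s=(\tau,\varphi)$ under (C), and $f^u=(w,\tau)$, $f^s=\varphi$ under (E). Given a forward orbit $(f_n)$ in $\mathcal N$ and any value of $\tilde f_0^s$, there is exactly one orbit $(\tilde f_n)$ in $\mathcal N$ of the same type with $\tau_n-\tilde\tau_n$ bounded. For a fixed $\nu<1$ it satisfies*
$$|f_n-\tilde f_n|_*\le\nu^n|f_0^s-\tilde f_0^s|_*.$$

*Proof.* Put $\nu=(1+\mu)/(1+2\mu)$. Under (E), rewrite the middle equation of (11) as $\tau=T_\omega^{-1}(\tau'-E)$ and solve it for $\tau$ by contraction. In both cases (11) becomes
$$(f^u,f'^s)=\Gamma_\omega(f'^u,f^s),\qquad\operatorname{Lip}\Gamma_\omega\le\nu.$$

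Consider the operator on sequences in $Q\times\mathcal I\times\mathcal B$ that replaces each $(f_n^u,f_{n+1}^s)$ by $\Gamma_{\omega_n}(f_{n+1}^u,f_n^s)$. By Proposition 5, its fixed points are exactly the orbits in $\mathcal N$. It is a $\nu$-contraction in the supremum metric on each of two complete spaces:

- the bounded two-sided sequences, which it preserves because $\Omega$ is finite;
- the forward sequences at bounded distance from a given orbit, with prescribed initial $s$-coordinate.

Along orbits, boundedness can be tested on $\tau$ alone, since $|w-W(\tau)|\le1$ and $W$ is Lipschitz. This proves both existence and uniqueness statements.

The same construction in $\mathcal A$ shows that the two-sided orbits are analytic. The $j$-th iterate of the operator at position $0$ involves only the types $\omega_n$ with $|n|\le j$. This gives continuity and completes (H1).

For two orbits of the same type, the distances in the two coordinates satisfy
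$$\max(d_n^u,d_{n+1}^s)\le\nu\max(d_{n+1}^u,d_n^s).\tag{16}$$
If $d_n^u>\nu d_n^s$, then $d_{n+1}^u\ge d_n^u/\nu$ and $d_{n+1}^s\le\nu d_{n+1}^u$, so the distance grows exponentially from then on. For orbits at bounded distance we therefore have $d_n^u\le\nu d_n^s$ for all $n$. Then (16) gives $d_{n+1}^s\le\nu d_n^s$. This proves the stated estimate and (H3).

Finally, apply the same argument to $D\Gamma_{\omega_n}$ along a two-sided orbit in $\mathbb R^3\times\mathcal A$. Each $s$-component at time $n$ determines a unique bounded forward solution of the linearized equations. The initial vectors of these solutions form a graph $E_n^s$ of slope at most $\nu$, and $DR$ maps it into $E_{n+1}^s$ with norm at most $\nu$.

Inequality (16) is symmetric under reversing time and exchanging $u$ with $s$. So the bounded backward solutions form a graph $E_n^u$ over the $u$-coordinates, of slope at most $\nu$. It is mapped onto $E_{n+1}^u$ with expansion at least $1/\nu$. Two such graphs are uniformly complementary, which proves (H2). ∎

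## 7. Rigidity

**Proposition 7.** *In the setting of Proposition 6, let $f,\tilde f$ have the same type in $\Omega^{\mathbb N}$, and suppose their orbits eventually lie in $\mathcal N$. They are $C^1$-equivalent if and only if $\tau_n-\tilde\tau_n$ is bounded. If both orbits are bounded, they are $C^{1+r}$-equivalent for some $r>0$.*

*Proof.* The endpoints of the successive return intervals lie on the critical orbits and tend to $0$. So a $C^1$-equivalence forces $q_n/\tilde q_n\to1$. Since $\log q=W_+(\tau)-W_-(\tau)+O(1)$, Lemma 4(i) shows that $\tau_n-\tilde\tau_n$ is bounded.

Conversely, suppose it is bounded. By Proposition 6, $|f_n-\tilde f_n|=O(\nu^n)$, where $1/2<\nu<1$. In the rest of this proof constants may depend on $N$, $f$ and $\tilde f$.

*Coding.* Let $I_n$ be the interval of $f_n$. The maps
$$g(y)=\pm G_\pm^k(\pm\sigma y),\qquad0\le k\le a_\pm,$$
formed at level $n$, send $I_{n+1}$ onto disjoint subintervals of $I_n$. By (2) and Lemma 1, the functions $\log Dg$ are uniformly Lipschitz, and $Dg\le1/2$ on $J$ for large $n$.

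Each code $(g_n)$ therefore determines points $y_n=g_n(y_{n+1})$. The points $y_0$ form a Cantor set, and equal codes define an increasing homeomorphism $\chi:y_0\mapsto\tilde y_0$.

Follow a postcritical point of $f_n$ to its first visit to the return interval. This expresses it as the image under some $g$ of a postcritical point of $f_{n+1}$, in a way determined by the types. Hence $\chi$ matches the critical orbits.

*Comparison at one level.* For large $n$, Lemma 1, (2) and (12) give $\log(\sigma/\tilde\sigma)=O(\nu^n)$. They also give
$$\ell_k(t)-\tilde\ell_k(\tilde t)=O(\nu^n),\qquad\Delta_k(t)-\tilde\Delta_k(\tilde t)=O(\nu^n)\qquad(1\le k\le N),\tag{17}$$
whenever $t,\tilde t\in[-u/4,K]$ and $|t-\tilde t|=O(\nu^n)(v+|t|)$.

Consequently $|y_n-\tilde y_n|\le O(\nu^n)+\frac12|y_{n+1}-\tilde y_{n+1}|$, so $|y_n-\tilde y_n|=O(\nu^n)$. Using (17) again,
$$d_n(y):=\log D\tilde g_n(\tilde y_{n+1})-\log Dg_n(y_{n+1})=O(\nu^n).$$
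Put $d(y)=\sum_nd_n(y)$.

*Difference quotients.* Suppose the codes of $y$ and $y^*$ first differ at position $m$. Put
$$\Theta_n=\log\frac{|\tilde y_n-\tilde y_n^*|}{|y_n-y_n^*|}.$$
We claim that $\Theta_m=O(\nu^m)$. If $y_m$ and $y_m^*$ lie in noncentral pieces on opposite sides of $0$, this follows directly from (17).

Otherwise, up to symmetry, $y_m=G^k(t)$ and $y_m^*=G^k(t^*)$ with $k\ge0$, where $t=\sigma y_{m+1}$ and $t^*=G^j(\sigma y^*_{m+1})$ for some $j\ge1$. By Lemma 2, $t^*\ge c\min u\ge2K\sigma$. So (17) gives $\tilde t^*-\tilde t=(t^*-t)(1+O(\nu^m))$.

Affinely corresponding points of $[t,t^*]$ and $[\tilde t,\tilde t^*]$ satisfy the hypothesis of (17). Hence the averages of $DG^k$ and $D\tilde G^k$ over these intervals agree up to a factor $1+O(\nu^m)$. This proves the claim, without any use of bounded geometry.

For $n<m$, the difference $\Theta_n-\Theta_{n+1}$ is the logarithm of a ratio of averages of $D\tilde g_n$ and $Dg_n$. It is $O(\nu^n)$ by (17). It also equals $d_n(y)+O(2^{n-m})$, because the intervals of averaging have length $O(2^{n-m})$. Use the second estimate for $n\le m/2$ and the first for $n>m/2$. Summing gives
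$$\frac{\chi(y^*)-\chi(y)}{y^*-y}=\exp\bigl(d(y)+O(\nu^{m/2})\bigr).$$

Since $m\to\infty$ uniformly as $|y-y^*|\to0$, Whitney's theorem extends $\chi$ to a $C^1$ function with derivative $e^d$ on the Cantor set. Its derivative is positive outside finitely many gaps. As $\chi$ is increasing on the Cantor set, it can be corrected in those gaps to a diffeomorphism.

If the orbits are bounded, the derivatives $Dg$ and the gaps between pieces are bounded below uniformly in $n$. Then $|y-y^*|\ge c^{m+1}$, so $\nu^{m/2}=O(|y-y^*|^r)$ for some $r>0$. The extension can then be taken $C^{1+r}$. ∎

## 8. Proofs of the theorems

### Theorem A

Choose $M_1\in(\Lambda,1/\theta)$ and $0<m_1<1-\theta M_1$. Put $\mathcal I=\beta b_0[m_1,M_1]$ and $N=2\Lambda b_0$. By (7), $(\Omega,\mathcal I)$ is $e^{-cb_0}$-thin, with $c$ depending on $m_1$. Lemma 4(ii) gives
$$|DT_\omega|\le\theta+o(1),\qquad T_\omega(\mathcal I)\subset\beta b_0[1-\theta M_1,\Lambda]+O(1).$$
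So (C) holds, and Propositions 5–7 give parts 1 and 2.

For part 3 we use these facts from [MW1, Definition 4.1, Theorem 4.3, Lemma 4.7]. Maps in $\mathcal K$ are defined on $[0,1]$, and their diffeomorphic parts have distortion at most $b_0^{-2}$. Their critical point $c_f$ satisfies
$$\alpha^{-b_0/\alpha}\le1-c_f\le C\alpha^{-b_0\sigma_0/\alpha^2}.$$
For the maps in question, all renormalizations stay in $\mathcal K$, and the images of both branches have length $1-o(1)$.

It follows that
$$\tau=\gamma^{-1}\log\frac{c_f}{1-c_f}+o(1)\in\beta b_0[\sigma_0/\alpha,1]+O(1).$$
Choosing also $m_1<\sigma_0/\alpha$, we get $\tau_n\in\mathcal I$ for all $n$. Then $\rho_n\le\varepsilon$ by (7), whose constants do not depend on $M$.

In our normalization the original domain lies in $[-K_0,K_0]$, by the inequality that bounded $u_\pm$. Extend each $\varphi_n$ from there to $J$, with oscillation at most $\delta$ and without increasing $\|\varphi_n\|$. Lemma 1 gives $\|\varphi_{n+1}\|\le C_\delta\varepsilon(1+\|\varphi_n\|)$. So eventually $\|\varphi_n\|=O(\varepsilon)$.

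From then on extend $D\varphi_n$ by constants, which preserves $\|\varphi_n\|_2$. Lemma 1 gives $\|\varphi_{n+1}\|_2\le C\varepsilon(1+\|\varphi_n\|_2)$. Thus the orbit enters $\mathcal N$, and Proposition 7 gives rigidity.

For a two-sided orbit with uniform $C^3$ bounds, the same estimates show that every $f_{-m}$ has an extension in $\mathcal N$. By Proposition 6, $f_0$ is within $O(\nu^m)$ of the map of (H1) with the same two-sided type. Let $m\to\infty$. ∎

### Theorem B

By symmetry assume $a\le b$, and take $N=2b$.

*Locating fixed points.* Let $f$ be admissible with $\tau'=\tau$, and put $\bar q=\max(q,1)$. By (4), $DG_+^a(0)\asymp DG_-^b(0)\le\kappa^b\bar q$.

At each point $z=G_+^k(0)$, Lemma 2 gives $G_+(z)\ge c(z+\min u)$. Hence $DG_+(z)\ge cG_+(z)/(z+u_+)\ge c/\bar q$. So $(c/\bar q)^a\le C\kappa^b\bar q$, and (5) yields
$$a\langle\tau\rangle\ge c_1b.\tag{18}$$

By (7), the interval $\mathcal I_0=\{\tau:a\langle\tau\rangle\ge c_1b/2\}$ is $e^{-cb}$-thin. By Lemma 4(i), $T$ has a unique fixed point $\tau_*$. Applying (18) to the centre at $\tau_*$ shows that $\mathcal I:=[\tau_*-1,\tau_*+1]\subset\mathcal I_0$.

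*Hyperbolicity.* We check (C) or (E) on $\mathcal I$. Since $T(\tau_*)=\tau_*$, the derivative condition implies the inclusion in each case.

If $a$ exceeds a suitable constant, then $DT\le-2$ by Lemma 4(i), and (E) holds. For each of the finitely many remaining $a$, Lemma 4(ii) gives
$$\tau_*=\frac{\alpha\beta b}{a+1}+O(1),\qquad DT=-\theta_a+o(1)\text{ on }\mathcal I.$$
So (C) holds if $a<2\alpha-1$, and (E) holds if $a>2\alpha-1$.

If $a=2\alpha-1$, then $r=e^{-\gamma\tau}\asymp\alpha^{-b/(2\alpha)}$ on $\mathcal I$. Lemma 4(ii) gives $|DT|\ge1+cr^\gamma$. For this case apply §5 with $\delta=\frac12\log\alpha$, so that $\kappa^{b/(\alpha-1)}\asymp r^{1/\gamma}$. By (5), $q\ge c/r$, so (6) gives $\rho\le Cr^{1/\gamma}$. Thus $\mathcal I$ is thin with $\varepsilon=\alpha^{-b/(2\alpha)}$. Then $\mu=O(b^5r)=o(r^\gamma)$, and (E) holds.

In all cases the orbit given by (H1) is constant, by uniqueness. It is a hyperbolic fixed point $f_*$ of the stated index.

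*Uniqueness.* Let $f\in\mathcal P$ be fixed as a Lorenz map. Its renormalizations can differ only in their extensions to $J$. By (18), $\tau\in\mathcal I_0$, so Lemma 1 shows that $\|\varphi_n\|_2$ is eventually $O(\rho)$.

Proposition 5 on $\mathcal I_0$ then gives $T(\tau)-\tau=o(1)$. Since $DT\le1-c$, this forces $\tau\in\mathcal I$. So the orbit eventually lies in $\mathcal N$, and it converges to $f_*$ by (H3). Hence $f=f_*$ as Lorenz maps. ∎

### Theorem C

Put $N=2e^{c_0n_0}$. By (7) and its mirror version, $(\Omega,\mathbb R)$ is $Ce^{-cn_0}$-thin if $c_0<c/6$. By Lemma 4(i), $DT_\omega\le-3$ everywhere, so (E) holds. Lemmas 1 and 3 show that orbits starting in $\mathcal P$ enter $\mathcal N$ and stay there. This proves part 1.

For part 2, fix $(\tau_0,\varphi_0)$ and use (11) directly as an operator on forward sequences. It determines $w_n$ and $(\tau_{n+1},\varphi_{n+1})$ from $(w_{n+1},\tau_n,\varphi_n)$. Use the metric
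$$\sup_nN^{-3n/2}|f_n-\tilde f_n|_*$$
on the sequences at finite distance from a constant sequence.

Since $\operatorname{Lip}U\le C/N^2$ and $|DT_\omega|\le N$, the operator contracts by a factor $CN^{-1/2}$. Every orbit belongs to this space, since $|w_n|+|\tau_n|=O(N^n)$. So there is exactly one orbit of the given type with these initial data, and it depends on them in a Lipschitz way.

By Proposition 7, two maps in $\mathcal T$ are $C^1$-equivalent exactly when $\tau_n-\tilde\tau_n$ is bounded. By Proposition 6, each such class is a Lipschitz graph over $\mathcal B$. This proves part 3.

The bounded orbits form one class, and they converge to the horseshoe by (H1) and (H3). On any other orbit, $|\tau_n|$ at some time exceeds $1+\max_\omega|T_\omega(0)|$. From then on, $DT_\omega\le-3$ and $|E|\le1$ force $\tau_n$ to change sign and at least double in modulus at each step. By (5), the orbit degenerates. ∎

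### Theorem D

Fix $\delta$. We choose $M=M(\alpha,\delta)$ below, and then take $b$ large. "Very large" means large in terms of $a$ and $b$.

*The motion of $\tau$.* Let $f\in\mathcal P$ be renormalizable. By (7), $\rho\le C_\delta$, so $\hat u_\pm\le C\min u$ by Lemma 3. Integrating (2) gives $u_\mp\asymp z^\pm_{a_\pm}(0)$.

Replacing $\varphi$ by $0$ changes $\Phi$ by at most $\delta$, so $\ell_k(0)=\log s+p_k(x)+O(1)$. Thus $x=X(\tau)+O(1)$, and (3) and (4) give
$$\tau'=T(\tau)+O(b).$$

By (8), $Dp_k$ tends to $1/\alpha$ at $+\infty$ and to $\alpha^{-k}$ at $-\infty$. So (10) gives
$$DT(+\infty)=1-\frac{(a+1)(1-\alpha^{-b})}{\alpha-\alpha^{-b}},$$
and $DT(-\infty)$ is the same with $a$ and $b$ exchanged. As $b\to\infty$, these tend to $-\theta_a<0$ and $-\infty$. For large $b$ both are therefore negative, with product greater than $3$.

*Staying in $\mathcal P$.* Let $f$ be infinitely renormalizable. If $f\in\mathcal P(\delta,M)$ and $\tau$ is very large, then $\rho\le Ce^{-cb}$ by (7). Lemmas 1 and 3 give $f'\in\mathcal P(\delta,1)$, and $-\tau'$ is very large.

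Suppose instead that $f\in\mathcal P(\delta,1)$ and $-\tau$ is very large. Then $\tau'$ is very large and $u_+<u_-$. Put $m=\max\hat u_\pm$. Lemma 3 gives either $m\le(1-c)u_+$, or $m\le C\hat s_+\le Ce^{-\tau'}u_+$. In both cases $m\le(1-c)\min u$.

By Lemma 1, $|D\varphi'|\le C\rho$ on $[-m/\sigma,m/\sigma]$, an interval of bounded length. This bound depends only on $\alpha$ and $\delta$, and we choose $M$ larger than it.

Now $u'_-\le G'_+(u'_-)\le C(s'_+)^\gamma$, which tends to $0$ as $\tau'\to\infty$. Since $f'$ is renormalizable, $u'_+\le(G'_-)^{b+1}(0)$. This also tends to $0$, because $G'_-(y)\le C(y+u'_-)^{1/\alpha}$ on $[0,u'_+]$. Hence $\varphi'$ has arbitrarily small oscillation on the interval of $f'$, and $f'$ has an extension in $\mathcal P(\delta,M)$.

*Conclusion.* If $f_0\in\mathcal P$ and $\tau_0$ is very large, these two steps alternate forever, with $|\tau_{n+2}|\ge2|\tau_n|$. By (5), the orbit degenerates.

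It remains to find such a map. By the full family theorem ([MM, Theorem A]; see [MW1, Proposition 6.6]), for each $c_f\in(0,1)$ there is an infinitely $(a,b)$-renormalizable map on $[0,1]$ with critical point $c_f$ and identity diffeomorphic parts. It has $\varphi=0$. The image of its right branch has length at least $1-c_f$, so
$$e^{(\alpha-1)\tau}\ge c_f^\alpha(1-c_f)^{1-\alpha}.$$
Taking $c_f$ close to $1$ makes $\tau$ very large. ∎

## References

- [G] D. Gaidashev, *Renormalization for Lorenz maps of monotone combinatorial types*, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1204.2504.
- [GG] D. Gaidashev, I. Gorbovickis, *Complex a priori bounds for Lorenz maps*, arXiv:2002.05807.
- [GW] D. Gaidashev, B. Winckler, *Existence of a Lorenz renormalization fixed point of an arbitrary critical order*, arXiv:1107.4507.
- [MM] M. Martens, W. de Melo, *Universal models for Lorenz maps*, Ergodic Theory Dynam. Systems 21 (2001).
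- [MS] W. de Melo, S. van Strien, *One-Dimensional Dynamics*, Springer, 1993.
- [MW1] M. Martens, B. Winckler, *On the hyperbolicity of Lorenz renormalization*, Comm. Math. Phys. 325 (2014); arXiv:1205.0829. Numbering follows the arXiv version.
- [MW2] M. Martens, B. Winckler, *Instability of renormalization*, arXiv:1609.04473.
- [W1] B. Winckler, *A renormalization fixed point for Lorenz maps*, Nonlinearity 23 (2010); arXiv:0908.0723.
- [W2] B. Winckler, *The Lorenz renormalization conjecture*, arXiv:1805.01226.
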